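\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Fac}[Thm]{Fact}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\n}{\mathfrak n}
\newcommand{\HH}{\mathbb H^2\times\mathbb H^2}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}

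\begin{document}

\title[Compactification of Einstein moduli]
{Gromov--Hausdorff Compactification of Moduli\\ -- the case of Einstein four-manifolds --}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compactify the moduli space of Einstein metrics on any closed four-manifold by attaching the Gromov--Hausdorff limits of the metrics of diameter one. More generally, the Einstein four-manifolds of diameter one and bounded Euler characteristic form a precompact family. No bound on the Einstein constant and no K\"ahler condition is assumed.

When the Einstein constant tends to $-\infty$, the limits have dimension at most two, and this is sharp. These results are four-dimensional analogues of the collapse of hyperbolic surfaces to metrized graphs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Recall that non-collapsed Einstein metrics of bounded diameter and bounded Einstein constant on a closed four-manifold subconverge to an Einstein orbifold \cite{An89,BKN}. If $\Ric=-3g$, the diameter may also diverge. By Anderson \cite{An92} and Cheeger--Tian \cite{CT}, the thick parts then converge to complete Einstein orbifolds of finite volume, while the rest collapses with bounded curvature away from boundedly many balls. This picture is parallel to the Deligne--Mumford compactification (see the survey \cite{An08}). It does not tell how large the collapsed part is as a metric space. That part has small volume, but so do its unit balls.

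For curves, Odaka \cite{Od} introduced a different compactification, which retains exactly this information. He rescales the hyperbolic metrics to diameter one and attaches their Gromov--Hausdorff limits, which are metrized graphs. Gromov's precompactness theorem is unavailable, since the curvature tends to $-\infty$. Its place is taken by Shioya's theorem on surfaces of bounded total curvature \cite{Shi}, or by pants decompositions. Odaka conjectured that precompactness persists for K\"ahler--Einstein metrics on canonically polarized manifolds.

In this paper we prove precompactness for \emph{all} Einstein metrics in real dimension four, under a bound on the Euler characteristic alone. It comes from a sharp estimate: if $\Ric=-3g$ and the diameter is $D$, then $C(D/r)^2$ balls of radius $r$ cover the manifold, for $1\le r\le D$ (Theorem \ref{main}). We also show that outside $O(D)$ unit balls the metric is locally close to $\HH$ (Theorem \ref{model}). The precompactness part of Odaka's conjecture for complex surfaces is a special case.

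Our proof has two backgrounds.
\begin{enumerate}
\item Collapse with bounded curvature produces nilpotent algebras of Killing fields \cite{Fuk,CFG,Lo07}. The maximum principle for the volume of their orbits was used by Naber--Tian \cite{NT} and Lott \cite{Lo20}, and for negative Einstein metrics with cocompact symmetry by B\"ohm--Lafuente \cite{BL}.
\item Substatic manifolds have a Laplacian comparison theorem for the distance of a conformal metric, called the optical metric. This is due to Wylie \cite{Wy} and Borghini--Fogagnolo \cite{BF}.
\end{enumerate}
We combine them as follows. Suppose that $k\le2$ commuting Killing fields have orbits of volume density $\phi^k$, and let $x$ be the distance from the thick part in the metric $\phi^{-2}g$. Then $x^k$ is comparable to $\phi^{-k}$ away from the zeros of $\phi$, and it is \emph{superharmonic} up to summable errors. Its flux therefore counts unit balls. For one exact Killing field this superharmonicity is a case of the comparison in (ii). For two fields we have not found it in the literature. It gives at the same time that $x$ has no saddle points on the surface of orbits, which prevents the collapsed part from branching.

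For K\"ahler--Einstein metrics, pointed limits were identified by Song--Sturm--Wang \cite{SSW}, and the local collapse in toroidal degenerations by Zhang \cite{Zh}. Those works rely on an algebraic model of the degeneration, which we do not have. We expect that our limits with diverging Einstein constant are finite polyhedra, as they are for curves, but we do not prove this.

Section 2 states the results and constructs the compactification. Section 3 describes the local collapse, and Section 4 proves the comparison. We count unit balls in Section 5 and connected components in Section 6. All manifolds $M$ are closed and connected.

\section{Gromov--Hausdorff compactification of Einstein moduli}

\subsection{Precompactness}

\begin{Thm}\label{main}
For every $N$ there is $C$ with the following property. Let $(M^4,g)$ satisfy $\Ric=-3g$ and $\chi(M)\le N$, and have diameter $D\ge1$. Then for $1\le r\le D$ it is covered by at most $C(D/r)^2$ balls of radius $r$.
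\end{Thm}

Below, both factors of $\HH$ have curvature $-3$. The \emph{chart} at $p$ is a ball of fixed small radius in $T_pM$, with the metric pulled back by $\exp_p$. Closeness of charts is meant in $C^5$.

\begin{Thm}\label{model}
In the same situation, for every $\epsilon>0$, the chart at $p$ is $\epsilon$-close to a ball of $\HH$ for all $p$ outside $C(N,\epsilon)D$ unit balls.
\end{Thm}

Both theorems are proved in \S\ref{end}.

\begin{Cor}\label{precompact}
The Einstein four-manifolds of diameter one with $\chi\le N$ form a Gromov--Hausdorff precompact family. A limit along which the Einstein constants tend to $-\infty$ is covered by $C(N)\epsilon^{-2}$ balls of radius $\epsilon$ for each $\epsilon\le1$. In particular it has finite two-dimensional Hausdorff measure.
\end{Cor}

\begin{proof}
Let $\Ric=\lambda g$. If $\lambda\le-3$, apply Theorem \ref{main} with $D^2=-\lambda/3$ at the scales $\epsilon\ge1/D$, and the Bishop--Gromov inequality at smaller scales. If $\lambda>-3$, the latter suffices. In either case
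$$C\Bigl(\epsilon^{-2}+\frac{\epsilon^{-4}}{\max(1,-\lambda)}\Bigr)$$
balls of radius $\epsilon$ cover $M$. The assertions follow, the first by Gromov's criterion.
\end{proof}

\begin{Ex}
Let hyperbolic surfaces $\Sigma_i$ of fixed genus, rescaled to diameter one, converge to a graph $\Gamma$ as in \cite{Od}. Then $\Sigma_i\times\Sigma_i$ converges to $\Gamma\times\Gamma$. So the exponent $2$ is optimal. The bound on $\chi$ is also needed, as one sees from surfaces with more and more collars of the same great length.
\end{Ex}

\subsection{The construction of $\overline{\Ein(M)}^{\rm GH}$}

Let $\Ein(M)$ be the set of isometry classes of Einstein metrics of diameter one on $M^4$. Let $\overline{\Ein(M)}^{\rm GH}$ be its closure in the Gromov--Hausdorff space.

\begin{Cor}
The space $\overline{\Ein(M)}^{\rm GH}$ is compact and metrizable. It contains $\Ein(M)$, with its smooth topology, as an open dense subset.
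\end{Cor}

\begin{proof}
Compactness is Corollary \ref{precompact}. On a small Gromov--Hausdorff neighborhood of $g\in\Ein(M)$, the Einstein constants are bounded above by Myers' theorem. They are bounded below by Corollary \ref{precompact}, as $(M,g)$ has dimension four. With this bound, convergence to $g$ is smooth up to diffeomorphism \cite{Col,An90}. Hence a smaller neighborhood has uniformly bounded geometry, and its closure lies in $\Ein(M)$.
\end{proof}

\section{Collapse of Einstein four-manifolds}

From now on $(M,g)$ is as in Theorem \ref{main}. Positive constants $c,C$ depend only on $N$ and on parameters already fixed, and $a\asymp b$ means $cb\le a\le Cb$. Put $V(p)=\vol B(p,1)$.

Fix a maximal $1$-separated subset of $M$. The \emph{size} $|P|$ of $P\subset M$ is the number of points of this net within distance $1$ of $P$, and $\sum_Pf$ is the sum of $f$ over those points. By Bishop--Gromov, $V$ changes by a bounded factor on unit balls, and the $R$-neighborhood of $P$ has size at most $C(R)|P|$.

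\subsection{Limits with Killing fields}

\begin{Fac}[{\cite[Theorem 0.8]{CT}}]
There are absolute constants $\epsilon_0,C$ such that $\int_{B(p,1)}|\Rm|^2\le\epsilon_0$ implies $|\Rm|\le C$ on $B(p,1/2)$.
\end{Fac}

The Chern--Gauss--Bonnet formula bounds $\int|\Rm|^2$ and $\vol M$ by $CN$. So there is a set $S$ of at most $C$ points such that the curvature and all its derivatives are bounded where $d(\cdot,S)\ge3$. For $R\ge20$ put
$$E_R=\{d(\cdot,S)\le R\}\cup\{V\ge1/R\}.$$
Then $|E_R|\le C(R)$. A sequence $(M_i,p_i)$ is \emph{deep} if $p_i\notin E_{R_i}$ with $R_i\to\infty$.

\begin{Fac}[{\cite[\S3]{Fuk}, \cite[\S5]{Lo07}, \cite[\S3]{Lo10}}]
A deep sequence subconverges to a complete pointed length space $X$. The charts converge smoothly to Einstein balls $\tilde B$. Their deck transformations converge to closed local Lie groups $G$ of isometries, and $X$ is locally $\tilde B/G$. The Lie algebras $\n$ of these groups are nilpotent and form a local system of Killing fields.
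\end{Fac}

We call $X$ a \emph{limit}, and $\dim\n$ its \emph{rank}. By a diagonal argument, the family of pointed limits is compact. Functions on $X$ are regarded as invariant functions on the charts, and $\Delta$ is the four-dimensional Laplacian. For a Killing field $K$, Bochner's formula and the skew-symmetry of $\nabla K$ give
\begin{equation}\label{bochner}
\Delta\log|K|=3+\frac{|\nabla K|^2-2|\nabla|K||^2}{|K|^2}\ge3 .
\end{equation}

\begin{Lem}\label{basic}
\begin{enumerate}
\item The algebra $\n$ acts locally freely on a dense open set, and $\dim\n\le3$. The elements vanishing at a given point form a central subalgebra of dimension at most one. The zero set of a nonzero element is a totally geodesic surface, which we call an \emph{axis}.
\item Let $f\colon X\to[-\infty,\infty)$ be continuous, smooth where finite, and with finite supremum. Then $f\to\sup f$ and $\limsup\Delta f\le0$ along some sequence.
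\end{enumerate}
\end{Lem}

\begin{proof}
If $K(p)=0$, then $\operatorname{ad}K$ is nilpotent, and it is skew for the norm of $1$-jets at $p$. So $K$ is central. At a point of maximal orbit dimension such a $K$ acts trivially along and across the orbit, hence vanishes. Open orbits would give a central field of constant length, against \eqref{bochner}.

No $K$ has an isolated zero. Otherwise $\exp(sK)$ would have a nondegenerate fixed point for small $s$, and so would the deck transformations approximating it. Since a maximal torus of $SO(4)$ contains such rotations, this proves (i). For (ii), maximize $f-\epsilon(1+d(p,\cdot)^2)^{1/2}$ and use Laplacian comparison.
\end{proof}

Part (i) is local, and holds for any limit of charts centered in $\{d(\cdot,S)\ge5\}$.

\subsection{Short deck transformations}

For a deck transformation $\gamma$ of the chart at $p$, put $K_\gamma(y)=\exp_y^{-1}(\gamma y)$. Let $\xi(\gamma)$ be the $1$-jet of $K_\gamma$ at the center, and $|\gamma|=|\xi(\gamma)|$. An isometry depends smoothly on its $1$-jet. So for small $|\gamma|,|\gamma'|$, Taylor expansion gives $K_\gamma=O(|\gamma|)$ and
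\begin{equation}\label{taylor}
\begin{gathered}
K_{\gamma\gamma'}=K_\gamma+K_{\gamma'}+O(|\gamma||\gamma'|),\qquad
\operatorname{Lie}_{K_\gamma}g=O(|\gamma|^2),\\
[K_\gamma,K_{\gamma'}]=O\bigl(|\gamma||\gamma'|(|\gamma|+|\gamma'|)\bigr)\quad\text{if }\gamma\gamma'=\gamma'\gamma ,
\end{gathered}
\end{equation}
with any fixed number of derivatives.

We use a version of Gromov's short basis \cite{BK}. Fix a small $r_0$. Among the nontrivial $\gamma$ with $|\gamma|\le r_0$, let $\gamma_j$ be a shortest one such that $\xi(\gamma)$ has distance at least $|\gamma|/100$ from the span of $\xi(\gamma_1),\dots,\xi(\gamma_{j-1})$. If there is none, we set $|\gamma_j|=r_0$ and omit $\gamma_j$ from all products. Write $K_j=K_{\gamma_j}$.

\begin{Lem}\label{short}
If $r_0$ is small, the following hold on $\{d(\cdot,S)>6\}$.
\begin{enumerate}
\item Every $\gamma$ with $|\gamma|\le r_0$ equals $\gamma_1^{a_1}\gamma_2^{a_2}\gamma_3^{a_3}$, with $\sum|a_j||\gamma_j|\asymp|\gamma|$. Moreover $\gamma_1$ commutes with $\gamma_2$.
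\item There are smooth functions $\ell_j\asymp|\gamma_j|$, $j=1,2,3$, whose logarithms have bounded derivatives, and $V\asymp\ell_1\ell_2\ell_3$.
\item The rank of a limit is the number of $j$ with $\ell_j(p_i)\to0$. The corresponding fields $K_j/\ell_j(p_i)$ subconverge to a basis of $\n$.
\item Denote again by $\ell_j$ the limit of $\ell_j/\ell_j(p_i)$, for $j\le\dim\n$. If continuation along a path from $p$ to $q$ multiplies the norm of the $1$-jet of every $K\in\n$ by at most $\theta$, then $\ell_j(q)\le C\theta\ell_j(p)$.
\end{enumerate}
\end{Lem}

\begin{proof}
When $|\gamma|\to0$, the powers $\gamma^{\lfloor s/|\gamma|\rfloor}$ converge to the flow of $\lim K_\gamma/|\gamma|$. So this field lies in $\n$, and by Lemma \ref{basic} there is no $\gamma_4$ for small $r_0$.

In the range $\sum|a_j||\gamma_j|\le Cr_0$, the increments of $a\mapsto\xi(\gamma_1^{a_1}\gamma_2^{a_2}\gamma_3^{a_3})$ agree with those of $a\mapsto\sum a_j\xi(\gamma_j)$, up to a relative error $O(r_0)$. Write $\gamma=\gamma_1^{a_1}\gamma_2^{a_2}\gamma_3^{a_3}\gamma'$, starting from $a=0$. If $\gamma'\ne1$, let $\gamma_j$ be the last generator with $|\gamma_j|\le|\gamma'|$. Then $\xi(\gamma')$ is within $(\frac1{100}+\frac{\sqrt3}2)|\gamma'|$ of the lattice spanned by $\xi(\gamma_1),\dots,\xi(\gamma_j)$. So a change of $a$ multiplies $|\gamma'|$ by at most $0.9$, and iteration gives the expression in (i). The commutator of $\gamma_1$ and $\gamma_2$ is shorter than $\gamma_1$, hence trivial.

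It follows that for $r\le r_0$ the number of $\gamma$ with $|\gamma|\le r$ is comparable to $\prod_j\max(1,r/|\gamma_j|)$. This count determines the $|\gamma_j|$ up to constants, and it changes by a bounded factor when $p$ moves in the chart. For $r=r_0$ it is comparable to the number of sheets of the chart, hence to $1/V$.

A function $f$ on a chart gives a function $q\mapsto\sum\chi(y)f(y)/\sum\chi(y)$ near $p$, where $y$ runs over the preimages of $q$ and $\chi$ is a fixed bump function. This averaging preserves derivative bounds. It provides partitions of unity with bounded derivatives, and (ii) follows.

By (i), the elements of $G$ near the identity are limits of words in those $\gamma_j$ whose norms tend to zero. This gives (iii). For (iv), continue $\gamma_1,\dots,\gamma_j$ from $p$ to $q$. Their norms are at most $C\theta\ell_j(p)$. Their normalized limits are independent, so they cannot all be words in the first $j-1$ generators at $q$.
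\end{proof}

For $k=1,2$ put $m_k=(\ell_1\cdots\ell_k)^{1/k}$.

\begin{Lem}\label{speed}
There are smooth positive functions $\phi_k$ such that $\rho_k=(\phi_k/m_k)^k$ has the following properties.
\begin{enumerate}
\item The function $\rho_k^2$ and its derivatives are bounded, so $\rho_k$ is Lipschitz. For a constant $c_0$, wherever $\ell_k\le c_0\ell_{k+1}$ we have, with derivatives,
$$\phi_k^{2k}=|K_1\wedge\dots\wedge K_k|^2+O(\ell_km_k^{2k}).$$
\item On the ball of radius $c$ in each chart, either $\rho_k\ge c$, or $\rho_k\ge c\,d(\cdot,\Sigma)$ for a surface $\Sigma$ of bounded geometry. In a limit of rank at least $k$, the function $\rho_k$ vanishes only on axes.
\end{enumerate}
\end{Lem}

\begin{proof}
Suppose that $\ell_k/\ell_{k+1}$ is small. By Lemma \ref{short}(i), the first $k$ generators of overlapping charts, or of different sheets, differ by a matrix in $GL(k,\mathbb Z)$. By \eqref{taylor}, $|K_1\wedge\dots\wedge K_k|^2$ is therefore well defined up to $O(\ell_km_k^{2k})$. On such charts take this function plus $C\ell_km_k^{2k}$. On the other charts take $m_k^{2k}$. Averaging and patching defines $\phi_k^{2k}$ and proves (i).

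On a chart of the first kind, $\rho_k\ge c|\Xi|$ with $\Xi=K_1\wedge\dots\wedge K_k/m_k^k$. At a zero of $\Xi$ in a limit, some combination of the fields rotates about an axis. If $k=2$, another combination is nonzero and tangent to the axis. So $\nabla\Xi$ has rank two there. Compactness and the implicit function theorem give (ii).
\end{proof}

When passing to a limit, we divide $\phi_k$ and $m_k$ by $m_k(p_i)$.

\subsection{Limits of rank three}

\begin{Lem}\label{three}
A limit of rank three is $\mathbb R$ or $[0,\infty)$. The action is locally free except over the endpoint. For a suitable arclength coordinate $r$, and $r_1\le r_2$,
$$\ell_j(r_2)\ge c\,e^{c(r_2-r_1)}\ell_j(r_1)\qquad(j=1,2,3).$$
\end{Lem}

\begin{proof}
Follow a geodesic normal to the orbits, on the maximal interval where the action is locally free. A finite end of this interval is an axis. Let $\cL$ be the shape operator, $e^u$ the volume density, and $H=u'=\operatorname{tr}\cL$. The Einstein equations include
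$$\cL'+H\cL=3+\Ric_{\rm orb},\qquad H^2-|\cL|^2=6+{\rm scal}_{\rm orb}.$$
By Riccati comparison, $\cL$ is bounded at distance at least one from the ends.

If $\n$ is abelian, then $H^2\ge6$ and $H'=9-H^2$. Up to orientation, $H=3$ or $H=3\coth3r$. Also $|\cL-H/3|^2=\frac23(H^2-9)$. Hence $\cL\ge1/2$ at distance at least one from the end.

Let $\n$ be the Heisenberg algebra, and let $v$ be the length of a central field. The eigenvalues of $\Ric_{\rm orb}$ are $2B,-2B,-2B$ with $B>0$. By the Codazzi equation the center is an eigenspace of $\cL$, with eigenvalue $a=v'/v$. Write the other block as $b+\cL^\circ$ with $\cL^\circ$ traceless. The equations give
$$(e^ua)'\ge3e^u,\qquad (e^u|\cL^\circ|)'=0,\qquad b'=ab-b^2-B-\tfrac12|\cL^\circ|^2 .$$
In particular $(b/v)'<-v(b/v)^2$. By the first inequality we can orient the interval so that $a>0$ near its upper end. That end is not an axis, so it is infinite and $\int v\,dr=\infty$. Then $b>0$ everywhere, since otherwise $b/v$ would blow up. If $a$ were negative near the lower end, the same argument would give $b<0$. Thus $a,b>0$.

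If the lower end is infinite, $e^u$ is integrable there and $\cL^\circ$ is bounded. If it is an axis, then $e^u\to0$ and only the eigenvalue $a$ is unbounded. In both cases $\cL^\circ=0$, so $\cL>0$.

By compactness, at distance at least one from the end we have $\cL\ge c$, and $|K|$ is comparable to the norm of its $1$-jet. Lemma \ref{short}(iv) now gives the inequality. Since $H>0$, no element of $G$ reverses the normal. Since $\ell_1$ grows, the geodesic does not close up in $X$.
\end{proof}

\section{Optical distances and comparison}

We drop the index $k\in\{1,2\}$ from $m,\phi,\rho$ when it is understood.

\subsection{The case of exact symmetry}

Let $X_1,\dots,X_k$ be commuting, pointwise independent Killing fields, and $\phi=|X_1\wedge\dots\wedge X_k|^{1/k}$. Let $h$ be the local quotient metric, $A$ the O'Neill tensor, and $\hat h=\phi^{-2}h$. Along an $\hat h$-geodesic, $s$ denotes the $h$-arclength and $\nu$ the $h$-unit tangent. A prime denotes the derivative in an $\hat h$-arclength parameter $x>0$. Put $w=\log\phi$ and $\beta=-w'$.

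Let $\cL^\circ$ be the traceless part of the shape operator of the orbits in the direction $\nu$. O'Neill's formulas read
\begin{gather}
\Delta w=\Delta_hw+k|\nabla w|^2=3+|A|^2/k,\label{logphi}\\
\Ric_h(\nu,\nu)=-3+k\nabla^2w(\nu,\nu)+kw_s^2+|\cL^\circ|^2+2|A_\nu|^2.\notag
\end{gather}
The conformal change in dimension $4-k$ gives
$$\widehat{\Ric}(\nu,\nu)=\Ric_h(\nu,\nu)+(2-k)\bigl(\nabla^2w(\nu,\nu)+w_s^2-|\nabla w|^2\bigr)+\Delta_hw .$$
The geodesic equation gives $w_{ss}=\nabla^2w(\nu,\nu)+w_s^2-|\nabla w|^2$. Therefore, with $Q=|\cL^\circ|^2+2|A_\nu|^2+|A|^2/k\ge0$,
\begin{equation}\label{ricci}
\widehat{\Ric}(\partial_x,\partial_x)=\phi^2(2w_{ss}+Q)=-2(\beta'+\beta^2)+\phi^2Q .
\end{equation}
For an invariant function $y$ whose $\hat h$-gradient at the point considered is $\partial_x$,
\begin{equation}\label{lap}
\phi^2\Delta y=\hat\Delta y-2\beta .
\end{equation}

Sum the index form of $\hat h$ over the fields $Je_i$, where the $e_i$ are $3-k$ parallel orthonormal normals. The integrand is $(3-k)J'^2+2(\beta'+\beta^2)J^2-\phi^2QJ^2$. Take
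$$J=\chi J_0,\qquad J_0=\phi^{-k}x^{1-k},$$
with any function $\chi$. Direct expansion gives our main identity:
\begin{equation}\label{index}
\begin{split}
(3-k)J'^2+2(\beta'+\beta^2)J^2={}&\Bigl(\bigl(2\beta-\tfrac{k-1}x\bigr)J^2\Bigr)'+(3-k)\chi'^2J_0^2\\
&-2(k-1)\bigl(\beta-\tfrac1x\bigr)^2J^2 .
\end{split}
\end{equation}
Up to the cost of the cutoff $\chi$, a distance function $x$ thus satisfies $\hat\Delta x\le2\beta-(k-1)/x$. By \eqref{lap} this means $\Delta x^k\le0$.

\subsection{The distance functions}

\begin{Lem}\label{ascent}
There is $R_0$ with the following property. Let $p\notin E_{R_0}$. Assume $\ell_2(p)>\ell_1(p)^{1/2}$ if $k=1$, and $\ell_2(p)<1/R_0$ if $k=2$. Then $m(q)\ge2m(p)$ for some $q\in B(p,R_0/2)$.
\end{Lem}

\begin{proof}
Otherwise $m$, and hence $\phi$, is bounded on some limit. For $k=2$ this limit has rank two by Lemma \ref{three}. In both cases $\ell_k/\ell_{k+1}\to0$. So $\Delta\log\phi\ge3$ by Lemma \ref{speed} and \eqref{logphi}, against Lemma \ref{basic}(ii).
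\end{proof}

\begin{Def}
Let $U_k$ be the set of points at distance more than one from the set where the hypotheses of Lemma \ref{ascent} fail. For $p\in U_k$ put
$$x(p)=\inf\Bigl\{\frac1{m(q)}+\int\frac{ds}{\phi}\Bigr\},$$
the infimum being over paths in $\overline{U_k}$ from a point $q\in\partial U_k$ to $p$. A \emph{ray} is a segment in $U_k$ of a minimizing path, parametrized by $g$-arclength. We write $\partial_s$ for the derivative along rays. It is defined almost everywhere for Lipschitz functions.
\end{Def}

By Lemma \ref{speed}(ii), each point starts a short path on which $\rho(s)\ge c(\rho(0)+s)$. From its end one can travel while keeping $\rho\ge c$. Iterating Lemma \ref{ascent} leads to $\partial U_k$, since $M$ is compact, and the costs of the steps form a geometric series. This gives the upper bounds in
\begin{equation}\label{xm}
xm\asymp1+\log^+(1/\rho)\quad(k=1),\qquad xm\asymp1\quad(k=2).
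\end{equation}
The lower bounds hold at distance at least one from $\partial U_k$. They come from the last unit of length of a path, as $\rho$ is Lipschitz. In particular
\begin{equation}\label{rate}
\partial_s\log x=1/(x\phi)\ge c .
\end{equation}

For $k=2$, the same paths show that $\log x$ is uniformly H\"older. So $m(p_i)x$ subconverges to a continuous function $x$ on any limit of rank at least two. In a limit, a ray means a path along which $x$ increases by at least $\int ds/\phi$. Every point is the end of a ray which extends backwards indefinitely. Off the zeros of $\phi$, rays are horizontal and minimize the length for $\hat h$.

\subsection{Comparison with approximate symmetry}

For Lipschitz $\zeta$ put $\cD(\zeta)=\int_M\langle\nabla\zeta,\nabla x^k\rangle$.

\begin{Prop}\label{compare}
For $\kappa>0$ there are $\alpha,r_\kappa,C>0$ as follows. Suppose that each point of $B(p,2r_\kappa)$ is the end of a ray of length $L\ge1$ on which $\rho\ge\kappa$, $\ell_k\le c_0\ell_{k+1}$ and $d(\cdot,\partial U_k)\ge1$. Then for $\zeta\ge0$ supported in $B(p,r_\kappa)$,
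$$\cD(\zeta)\ge-C\bigl(\ell_k(p)^\alpha+e^{-\alpha L}\bigr)\,\|\zeta\|_{\rm Lip}\,\frac{V(p)}{m(p)^k}.$$
\end{Prop}

\begin{proof}
We may assume that $\ell=\ell_k(p)$ is small. Rescale $\phi$ and $x$ so that both are comparable to one at $p$. Let $\cE$ denote any factor $Ce^{CL}$. Shorten $L$, if necessary, to a small multiple of $\log(1/\ell)$, so that the factors $\cE$ below are at most $\ell^{-1/8}$. Put $\eta=\ell^{1/4}$. Fix one of the rays $\sigma$, with end $q$.

\begin{Step}[An invariant metric]
Lift a tubular neighborhood of $\sigma$ by the normal exponential map, and continue $\gamma_1,\dots,\gamma_k$ along it from $q$. By \eqref{taylor}, the fields $X_j=K_j/\ell_j(q)$ are Killing and commute up to errors $\cE\ell$. Their norms, and the inverse of $|X_1\wedge\dots\wedge X_k|$, are at most $\cE$.

For times at most $1/\cE$, the flow of $X_j$ is within $\cE\ell$ of a power of $\gamma_j$. So it changes $x$ by at most $\cE\ell$. At each point of $\sigma$, the function $x$ has an upper support function with gradient $\dot\sigma/\phi$ and Hessian at most $\cE$. Evaluating it at the flow times $\pm\sqrt\ell$ gives $|\langle\dot\sigma,X_j\rangle|\le\cE\eta^2$.

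Choose a slice of dimension $4-k$ containing $\sigma$ and almost orthogonal to the $X_j$. Their flows give coordinates $(z,\theta)$ on a tube of radius $1/\cE$, with the slice at $\theta=0$. Extend the coefficients of $g$ from the slice, independently of $\theta$. The resulting metric is invariant under the $\partial_{\theta_j}$. It and its function $\phi$ differ from the given ones by $\cE\ell$ in $C^3$.

The projection $\bar\sigma$ of $\sigma$ has $\hat h$-geodesic curvature at most $\cE\eta^2$, since $\sigma$ is an almost horizontal geodesic of $\phi^{-2}g$. So \eqref{ricci} holds along $\bar\sigma$ up to $\cE\eta^2$.
\end{Step}

\begin{Step}[A mean value inequality]
Let $\chi$ increase from $0$ to $1$ on the first unit of length of $\sigma$. Along $\sigma$ we have $J_0\asymp x\asymp1/\phi$. Hence $\int\chi'^2J_0^2\,dx\le Ce^{-cL}$ by \eqref{rate}.

Let $q'$ be within $\eta$ of $q$ in the chart, and write its projection as $\widehat{\exp}_{\bar q}(v)$. Vary $\bar\sigma$ by the field $\chi v^{\parallel}+\chi J_0J_0(q)^{-1}v^\perp$, where $v^\parallel$ is extended tangentially and $v^\perp$ is parallel in the normal bundle. Lift the varied path horizontally so that it ends at $q'$. Its initial point differs from that of $\sigma$ only in $\theta$, by at most $\cE\eta$. So the values of $x$ at the two initial points differ by at most $\cE\ell$.

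The first and second variation formulas now give $x(q')\le y(q')+\cE\eta^3$, where
$$y=x(q)+\hat h(\partial_x,v)+\tfrac12I(v^\perp)$$
and $I(v^\perp)$ is the index form of the normal part of our field. By \eqref{index},
$$\hat\Delta y(\bar q)\le2\beta-(k-1)/x+Ce^{-cL}+\cE\eta^2 .$$
By \eqref{lap}, $\Delta y^k(q)\le Ce^{-cL}+\cE\eta^2$. The $C^3$ norm of $y$ is at most $\cE$. Let $u=x^k$, and let $u_\eta(q)$ be the average of $u\circ\exp_q$ over the ball of radius $\eta$ in $T_qM$. We conclude that
\begin{equation}\label{mean}
u_\eta(q)-u(q)\le\eta^2\bigl(Ce^{-cL}+\cE\eta\bigr).
\end{equation}
\end{Step}

\begin{Step}[Integration]
The function $u$ is uniformly Lipschitz and semiconcave near $p$. So its Hessian is a measure of total mass at most $CV(p)$ on $B(p,\frac32r_\kappa)$. Taylor's formula along geodesics and the invariance of the Liouville measure give
$$\int\zeta\,(u_\eta-u)=-\frac{\eta^2}{12}\cD(\zeta)+O\bigl(\eta^3\|\zeta\|_{\rm Lip}V(p)\bigr).$$
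Together with \eqref{mean}, this proves the proposition.
\end{Step}
\end{proof}

\section{Counting unit balls}

We shall apply Proposition \ref{compare} to test functions which decrease along rays. Their flux is controlled by the measure $d\mu_k=m^{-k}d\vol$. A unit ball has $\mu_1$-measure comparable to $\ell_2\ell_3$, and $\mu_2$-measure comparable to $\ell_3$.

\subsection{The cutoff for $k=1$}\label{cut1}

By \eqref{xm}, $\rho\le Ce^{-cxm}$. Hence
$$\partial_s\log(xm)=\frac1{xm\rho}+O(1)\ge1$$
wherever $xm\ge C_0$, for a large constant $C_0$. Let $\zeta_0$ be the function of $xm$ which decreases linearly from $1$ to $0$ on $[C_0,2C_0]$. It is nonincreasing along rays. For $C_0$ large, every unit ball contains a ball of radius $c$ on which $\zeta_0=1$.

The condition $xm\le3C_0$ is preserved backwards along rays, and by \eqref{xm} it implies $\rho\ge c$. So Proposition \ref{compare} applies near $\supp\zeta_0$. Put $E=E_{R_0}$. Where $\ell_2\ge\ell_1^{1/3}$, the distance to $\partial U_1$ is at least $\min(d(\cdot,E),c\log(1/\ell_1))-C$. There the error factor of Proposition \ref{compare} is at most
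\begin{equation}\label{err1}
C\bigl(\ell_1^{\alpha_1}+e^{-\alpha_1d(\cdot,E)}\bigr)
\end{equation}
for some $\alpha_1\in(0,1/4]$, which we now fix.

\subsection{The cutoff for $k=2$}\label{cut2}

The \emph{defect} of a path is $\int ds/(x\phi)$ minus the increase of $\log x$. It is nonnegative, and it vanishes on rays. The next construction is the usual one of subsolutions in weak KAM theory (cf.\ \cite{FS}).

\begin{Lem}\label{lyap}
Let $O\subset U_2$ be open. Suppose that $\log\ell_j$ drops by at least one along every path in $O$ of length $L$ and defect at most $\eta$. Then there is a function $F_j=\log\ell_j+O(1)$ on $O$, locally Lipschitz with constant $C\rho^{-1/2}$, which decreases at rate at least $1/L$ along rays in $O$.
\end{Lem}

\begin{proof}
For large $C_1$, along any path of length $L$ in $O$ the increase of $\log\ell_j$ is at most $C_1\cdot\text{defect}-1$. Let $F_j(p)$ be the infimum of
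$$\log\ell_j(q)+C_1\cdot\text{defect}-\text{length}/L$$
over all paths in $O$ from any point $q$ to $p$. Subdividing paths gives $\log\ell_j-C\le F_j\le\log\ell_j$. Prolonging them gives the other assertions.
\end{proof}

\begin{Lem}\label{tube}
For all small $\delta_3$ the following hold outside $E_{1/\delta_3}$. In (iii)--(v), $p$ is any point with $\ell_3(p)\le\sqrt{\delta_3}$.
\begin{enumerate}
\item $\sum_{\{\ell_3\le\delta_3\}}V^{\alpha_1/2}\le\frac12\sum_MV^{\alpha_1/2}$.
\item A function $F_3$ as in Lemma \ref{lyap} exists on $\{\ell_3<\delta_3\}$, with constants independent of $\delta_3$.
\item Either $\rho(p)>\delta_3$ and the rays ending at $p$ make angles at most $1/10$ with each other, or $\rho>\delta_3$ and $\log x\le\log x(p)-\delta_3$ on $\partial B(p,1/2)$.
\item For any $t$, a connected subset of $\{\log x=t\}\cup\{\rho\le\delta_3\}$ containing $p$ has diameter at most one.
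\item The chart at $p$ is not $\delta_3$-close to $\HH$.
\end{enumerate}
\end{Lem}

\begin{proof}
As $\delta_3\to0$ we obtain limits of rank three, and use Lemma \ref{three}. Fix a large $L$. To each net point in the first sum of (i), assign a net point at distance about $L$ where $V$ is larger by a factor $ce^{cL}$. Each point is assigned at most $CL$ times, since the limit is an interval. This proves (i).

Along a path of length $L$ and defect at most one, $\log m$ drops by at least $cL-C$, by \eqref{xm} and \eqref{rate}. So $r$, and then $\log\ell_3$, drop by such an amount too. This proves (ii).

In the limit, $x$ is a function of $r$, and $m\to\infty$ backwards along rays. So $x$ is strictly decreasing in $r$, and all rays point along $-\partial_r$. Moreover $\rho>0$ off the endpoint. This gives (iv), and also (iii), whose second alternative holds at the endpoint. Finally, $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ has no nilpotent subalgebra of dimension three, which gives (v).
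\end{proof}

Fix such a $\delta_3$. We next show that rays near an axis run into it.

\begin{Lem}\label{axis}
For every small $\rho_0$ there is $R$ as follows. Let $p\notin E_R$ satisfy $\ell_2\le1/R$, $\ell_3\ge\delta_3^5$ and $\rho_0/4\le\rho\le4\rho_0$. Then $|\nabla\rho|(p)\ge c$, and every ray ending at $p$ makes an angle at most $1/10$ with $-\nabla\rho$.
\end{Lem}

\begin{proof}
Consider the compact family of limits of rank two arising from sequences with $\ell_3(p_i)\ge\delta_3^5$. It suffices to show, uniformly in this family, that $|\nabla\rho|\ge c$ and that the angle tends to zero as $\rho(p)\to0$.

First, a point with small $\rho$ is near an axis. Indeed, take members of the family with $\rho(p)\to0$. In their limit some $K$ rotates about an axis through $p$, say with period one. For approximating fields $K'$, the element $\exp K'\in G$ is near the identity. By Lemma \ref{short}(i) and the lower bound for $\ell_3$, it equals $\exp K''$ with $K''\in\n$ small. So $K'-K''$ generates a circle action near $p$, which fixes the center of mass of a small orbit.

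Normalize $m(p)=1$, and let $r$ be the distance to the axis. On a half-disc of uniform radius,
$$h=dr^2+a^2dz^2,\qquad\phi^2=rb,$$
where $\log a$ and $\log b$ are uniformly smooth. Thus $|\nabla\rho|\ge c$ for small $r$, and the direction of $\nabla\rho$ tends to $\partial_r$.

Fix a small $r_*$ such that $a^2/(rb)$ decreases in $r$ for $r\le r_*$. For $r_1\le r_*$, the map $r\mapsto\max(r,r_1)$ strictly shortens in $\hat h$ any path which dips below $r_1$ and returns. So rays have no such dips. Since $xm\asymp1$, a ray spends a time at most $C\sqrt{r_*}$ in $\{r\le r_*\}$. Hence the ray ending at $p$ comes from $r=r_*$ within the half-disc, with $r$ nonincreasing.

Let $\vartheta$ be its angle with $-\partial_r$. The momentum $\hat h(\partial_z,\partial_x)=a\sin\vartheta/\phi$ has bounded derivative in $x$, because $|\partial_z\hat h|_{\hat h}\le C$. So it stays bounded by $C(r_*)$, and $|\sin\vartheta|\le C\sqrt r$.
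\end{proof}

Fix a small $\rho_0<\delta_3/4$. For a large $R_1$ put
$$E=E_{R_1},\qquad\Omega=\{\ell_2<1/R_1\}\setminus E,\qquad O=\Omega\cap\{\rho>\rho_0/2,\ \ell_3>\delta_3^5\}.$$
Lemmas \ref{tube}(ii) and \ref{axis} give the following property.
\begin{equation}\label{back}
\parbox{0.85\textwidth}{A ray ending in $\{\rho>\rho_0/2,\ \ell_3>\delta_3^4\}$, followed backwards, stays in $O$ as long as it stays in $\Omega$.}
\end{equation}

\begin{Lem}\label{decay}
If $R_1$ is large, a function $F_2$ as in Lemma \ref{lyap} exists on $O$.
\end{Lem}

\begin{proof}
Let $R_1\to\infty$ and let the defect tend to zero. By Lemma \ref{short}(iv), it suffices to show that $|K|(L)\le Ce^{-cL}|K|(0)$ for every $K\in\n$, along any ray of length $L$ with $\rho\ge\rho_0/2$ in a limit of rank two.

Along this ray $\phi\asymp1/x$ decays exponentially. So
$$\tau(s)=\phi(s)^{-1}\Bigl(\phi(L)+\int_s^L\phi\Bigr)\asymp1,\qquad \tau_s=-1-w_s\tau .$$
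Put $\Lambda=\log(\phi(0)/\phi(L))$. Since $(\log\phi\tau)_s=-1/\tau$, we have $\int ds/\tau=\Lambda+O(1)$.

By \eqref{ricci}, the index form is $\int\phi\,(J_s^2-2w_{ss}J^2-QJ^2)\,ds$, and it is nonnegative for $J$ vanishing at the ends. Take $J^2=\tau/\phi$, cut off at both ends at bounded cost, and integrate by parts. We get
$$\int Q\tau\,ds\le\int\frac{\frac14-\tau_s-\tau_s^2}{\tau}\,ds+C\le\frac\Lambda4+C .$$
Therefore $\int|\cL^\circ|\,ds\le\int(Q\tau+\frac1{4\tau})\,ds\le\Lambda/2+C$. As $\partial_s\log|K|\le w_s+|\cL^\circ|$, we obtain $|K|(L)\le Ce^{-\Lambda/2}|K|(0)$.
\end{proof}

Fix $R_1$. On $\Omega$, let $\zeta_0$ be the product of two cutoffs. The first increases linearly from $0$ to $1$ for $\rho\in[\rho_0,2\rho_0]$. The second is a nondecreasing Lipschitz function of $F_3$, equal to $0$ where $\ell_3\le\delta_3^3$ and to $1$ where $\ell_3\ge\delta_3^2$. Then $\zeta_0$ is nonincreasing along rays. By \eqref{back}, Proposition \ref{compare} applies near its support, with an error factor at most
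\begin{equation}\label{err2}
C\bigl(\ell_2^{\alpha_2}+e^{-\alpha_2d(\cdot,E)}\bigr)
\end{equation}
for some $\alpha_2>0$.

\subsection{The flux estimate}

We treat both values of $k$ together, each with its own $E$ and $\zeta_0$. The values of $-\log m$ along $\partial E$ lie within $C$ of boundedly many numbers $t_j$. Hence, outside $E$,
\begin{equation}\label{range}
\min_j|\log m+t_j|\le C(1+d(\cdot,E))\le CD .
\end{equation}
(If $E$ is empty, add one point to it.) So $e^{-\alpha_kd(\cdot,E)/2}\le Cb(\log x)$ near $\supp\zeta_0$, where $b(t)=\sum_je^{-c|t-t_j|}$. Put
$$\Psi=1+\int_{\log x}^\infty b\,dt+(k-1)e^{\alpha_2F_2/2},\qquad \omega=b(\log x)+(k-1)\ell_2^{\alpha_2/2}.$$
Near $\supp\zeta_0$, the function $\Psi$ is bounded and Lipschitz, and $\partial_s\Psi\le-c\,\omega$.

For a large $R$ define the sets
$$P_1=E_R\cup\{\ell_2\le\ell_1^{1/3}\},\qquad P_2=E_R\cup\{\ell_2\ge1/R\}.$$
For $T\in\mathbb R\cup\{\infty\}$ our test function is
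$$\zeta=\zeta_0\zeta_1\Theta\Psi,\qquad \zeta_1=\min(1,d(\cdot,P_k)),\qquad\Theta=\min(1,e^T/x).$$
Finally put
$$\cS_1=1+\sum_MV^{\alpha_1},\qquad \cS_2=1+\sum_{\{\ell_2\ge1/R\}\setminus E_R}\min(1,e^Tm_2).$$
Let $\{\theta_a\}$ be a uniformly Lipschitz partition of unity, of bounded multiplicity, subordinate to balls as in Proposition \ref{compare}.

\begin{Prop}\label{flux}
For a suitable fixed $R$ and all $T$,
$$\int\zeta_1\Theta\bigl(\zeta_01_{\{x>e^T\}}+|\partial_s\zeta_0|\bigr)d\mu_k+\sum_a|\cD(\theta_a\zeta)|\le C\cS_k .$$
\end{Prop}

\begin{proof}
Near $\supp\zeta$, the integral of $\Theta\,d\mu_k$ over a bounded neighborhood of $P_k$ is at most $C(R)\cS_k$. For $k=1$ this uses that $\ell_2\ell_3\le CV^{1/4}$ where $\ell_2\le\ell_1^{1/3}$.

Let $I$ be the integral in the statement, and $I'=\int\zeta_0\zeta_1\Theta\omega\,d\mu_k$. We have $\cD(\zeta)=\int\partial_s\zeta\,|\nabla x^k|$, and $|\nabla x^k|\asymp m^{-k}$ on $\supp\zeta$. All factors of $\zeta$ except $\zeta_1$ are nonincreasing along rays. So
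\begin{equation}\label{upper}
\cD(\zeta)\le-c(I+I')+C(R)\cS_k .
\end{equation}

On $\supp\zeta$, the errors \eqref{err1} and \eqref{err2} are at most $\epsilon(R)\omega+C(2-k)\ell_1^{\alpha_1}$, where $\epsilon(R)\to0$ as $R\to\infty$. Note that $\ell_1^{\alpha_1}\ell_2\ell_3\le CV^{\alpha_1}$ and $\|\theta_a\zeta\|_{\rm Lip}\le C\Theta$.

Each point of $\supp\zeta$ is within a bounded distance of $P_k$, or of a ball of radius $c$ on which $\zeta_0\zeta_1=1$. For $k=2$, to see this, first go backwards along a ray until $\ell_3\ge\delta_3$. The functions $\Theta$, $\omega$, $V$ and $m$ change by bounded factors over that distance. Proposition \ref{compare} therefore bounds the sum of the negative parts:
$$\sum_a\cD(\theta_a\zeta)^-\le C\epsilon(R)I'+C(R)\cS_k .$$
The first constant $C$ here and the constant $c$ in \eqref{upper} are independent of $R$. For large $R$ we obtain $I+I'\le C\cS_k$, and then the same bound for the negative parts. The positive parts are bounded by \eqref{upper}.
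\end{proof}

We now play the two values of $k$ against each other. The argument resembles the system of inequalities for lattices of Eskin--Margulis--Mozes \cite{EMM}. Sets defined by the $\ell_j$ are understood outside $E_R$.

\begin{Prop}\label{size}
We have $\cS_1\le C$ and $\cS_2\le CD$. Moreover, for all $T$ and $\delta>0$:
\begin{enumerate}
\item $|\{\ell_2\ge\delta,\ |\log\ell_1+T|\le1\}|\le C(\delta)$, and $|\{\ell_2\ge\delta\}|\le C(\delta)D$;
\item $|\{\ell_3\ge\delta_3,\ |\log m_2+T|\le1\}|\le CD$;
\item $|\{\ell_3\ge\delta_3,\ \rho_2\le2\rho_0\}|\le CD$.
\end{enumerate}
\end{Prop}

\begin{proof}
A point with $\ell_2\ge\delta$ near $\{\ell_2\le\ell_1^{1/3}\}$ has $V\ge c(\delta)$, so such points form a set of bounded size. Hence Proposition \ref{flux} for $k=1$, with $T-C$ in place of $T$, bounds the first set in (i) by $C(\delta)\cS_1$.

Summing over $T$, and using $\ell_1\le C$ and \eqref{range}, we get
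$$\cS_2\le C\cS_1\min(1+|T|,D).$$
Proposition \ref{flux} for $k=2$ gives the same bound for the set in (ii). On that set $V\asymp e^{-2T}$. So $\sum_{\{\ell_3\ge\delta_3\}}V^{\alpha_1/2}\le C\cS_1$, and Lemma \ref{tube}(i) yields $\sum_MV^{\alpha_1/2}\le C\cS_1$.

For any $v>0$ the set $\{V\ge v\}$ has size at most $C(v)$. Thus
$$\cS_1\le C(v)+Cv^{\alpha_1/2}\cS_1 .$$
Since $\cS_1$ is finite, a small $v$ gives $\cS_1\le C$. This proves everything except (iii).

Consider a point of the set in (iii) which is not near $P_2$. By Lemmas \ref{speed}(ii) and \ref{axis}, within distance one of it there is a ball of radius $c$ on which $|\partial_s\zeta_0|\ge c$. Now use Proposition \ref{flux} with $T=\infty$, and $|P_2|\le CD$.
\end{proof}

\subsection{The equality case}

\begin{Lem}\label{rigid}
Suppose that on a limit of rank $k$ we have $\rho\ge c$, and that $x^k$ is harmonic. Then its charts are balls of $\HH$. If $k=1$, then $\n$ is spanned by a parabolic Killing field of one factor.
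\end{Lem}

\begin{proof}
The function $x$ is smooth, has unit $\hat h$-gradient, and satisfies $\hat\Delta x=2\beta-(k-1)/x$. Let $\mathrm{II}^\circ$ be the traceless second fundamental form of its level sets in $\hat h$. The Riccati equation and \eqref{ricci} give
$$|\mathrm{II}^\circ|^2+2(k-1)(\beta-1/x)^2+\phi^2Q=0 .$$
So $A=0$, and $\Delta\log\phi=3$. The function $\sigma=1/(x\phi)=|\nabla\log x|$ is bounded above and below, and $\Delta\log\sigma=k\sigma^2-3$. Lemma \ref{basic}(ii), applied to $\pm\log\sigma$, gives $\sigma^2=3/k$.

If $k=1$, the level sets are umbilic with principal curvature $\beta$. Hence $g=(dx^2+d\theta^2)/(3x^2)+g_\Sigma$, with $g_\Sigma$ independent of $x$. The Einstein equation gives $g_\Sigma$ curvature $-3$.

If $k=2$, then $\beta=1/x$ and $\cL^\circ=0$. Hence $h=ds^2+dz^2$, and the metric of the orbits is $e^{-2\sigma s}G(z)$ with $\det G=1$. The Einstein equations say that $\frac12G^{-1}G_z$ is constant, of squared norm $3$. In a suitable basis $G=\operatorname{diag}(e^{-2\sigma z},e^{2\sigma z})$, and we obtain $\HH$.
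\end{proof}

\begin{Prop}\label{edge}
For every $\epsilon>0$ the following holds outside a set of size $C(\epsilon)$. If $\ell_2(p)\ge\epsilon$, then the chart at $p$ is $\epsilon$-close to $\HH$, and $K_1/\ell_1(p)$ is $\epsilon$-close to a parabolic Killing field of one factor.
\end{Prop}

\begin{proof}
Take $k=1$ and $T=\infty$. The left side in Proposition \ref{flux} is then bounded. So if the assertion fails, it fails along a deep sequence for which the contribution of $B(p_i,i)$ to that left side tends to zero. The limit has rank one.

On a ball of fixed radius about $p_i$ we eventually have $\zeta_0>1/2$, since a point with $\zeta_0=1/2$ would contribute a definite amount. Thus $\rho\ge c$ on the limit, and $x$ passes to it. It is superharmonic by Proposition \ref{compare}. By semiconcavity the gradients converge in $L^1$ on charts. So the measure $-\Delta x\ge0$ vanishes on the limits of the functions $\theta_a\zeta$, whose sum is positive. Hence $x$ is harmonic, and Lemma \ref{rigid} gives a contradiction.
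\end{proof}

\section{Investigating the topology of level sets}

Proposition \ref{size} does not yet imply precompactness, since it allows $D$ thin arms of length $D$ each. To exclude them we bound the number of components of level sets. We use critical point theory of distance functions in the manner of Grove--Shiohama \cite{GS}.

In this section $k=2$. On $\Omega$ put
$$f_t=\max(\log x-t,\ \rho_0-\rho),\qquad W_t=\{f_t\ge0\},\qquad Z_t=\{f_t=0\}.$$
A level set of $x$ can break into pieces when it reaches an axis. The second entry of $f_t$ keeps these pieces connected along the axis.

\subsection{Absence of saddle points}

\begin{Def}
Let $\eta>0$, and let $p\in\Omega$ satisfy $\rho(p)>\rho_0/2$. We call $p$ \emph{regular} if some $Y\in T_pM$ with $|Y|\le1$ satisfies $\langle Y,\nu\rangle>\eta$ for the final directions $\nu$ of all rays ending at $p$, and also $d\rho(Y)<-\eta$ in case $\rho(p)\le2\rho_0$. We call $p$ \emph{enclosed} if $\rho>\rho_0$ and $\log x\le\log x(p)-\eta$ on some sphere about $p$ of radius at most one.
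\end{Def}

\begin{Lem}\label{saddle}
For small $\eta$, every $p\notin E_{1/\eta}$ with $\ell_2\le\eta$ and $\rho>\rho_0/2$ is regular or enclosed.
\end{Lem}

\begin{proof}
If $\ell_3\le\delta_3$, use Lemma \ref{tube}(iii). If $\ell_3\ge\delta_3$ and $\rho\le2\rho_0$, use Lemma \ref{axis}. A sequence of counterexamples with $\eta\to0$ therefore has a limit of rank two with $\rho(p)\ge2\rho_0$. Since its points are not regular, the limiting directions of rays contain $0$ in their convex hull. It suffices to show that $x$ has a strict local maximum at $p$ in the two-dimensional local quotient, for then the points are enclosed.

By \eqref{back}, the limiting rays keep $\rho\ge\rho_0/2$ backwards indefinitely. Use \eqref{index} with a cutoff far back. Each direction $\nu$ then gives a smooth upper support function $y_\nu$ of $x$ at $p$. Its gradient is $\nu/\phi$, and its $\hat h$-Hessian on $\nu^\perp$ is at most $2\beta(\nu)-1/(2x)$.

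If $0$ is interior to the convex hull, the first-order terms give a strict maximum. Otherwise two opposite directions $\pm\nu$ occur. Since $\beta(-\nu)=-\beta(\nu)$, the sum $y_\nu+y_{-\nu}$ has zero gradient, and its Hessian on $\nu^\perp$ is at most $-1/x$. At a nearby point where both $y_{\pm\nu}\ge x(p)$, the displacement along $\nu$ is of second order. There the sum is less than $2x(p)$, unless the point is $p$. So the maximum is strict.
\end{proof}

Fix $\eta$. The regular points form an open set, and the conditions on $Y$ are convex. So they are satisfied by a smooth vector field $Y$ on this set. Along its flow, $f_t$ increases at a rate at least $c$ wherever $|f_t|$ is small.

\subsection{The part of rank one}

\begin{Lem}\label{K}
There are $\delta>0$ and a closed set $\cV$ of bounded size as follows. Put $\cK=\cV\cup\{\ell_2\ge\delta\}$. The $3$-neighborhood of $M\setminus\cK$ lies in $\Omega\cap\{\ell_2\le\eta\}\setminus E_{1/\eta}$. For $p\in\cK\setminus\cV$:
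\begin{enumerate}
\item there is $q\in B(p,C)$ with $\ell_2(q)\ge\delta$ and $\ell_1(q)\ge2\ell_1(p)$;
\item if $\ell_2(p)=\delta$, $\rho(p)\ge\rho_0$ and $t=\log x(p)$, then the component of $Z_t$ through $p$ contains a point with $\ell_2>\delta$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\cV$ contain the exceptional set of Proposition \ref{edge} for $\epsilon=\delta$. Let it also contain $E_{R'}$, with $R'\ge1/\delta$ so large that $\ell_1\le\delta^2$ outside. If $\ell_2(p)\ge C_2\delta$, for a constant $C_2$ independent of $\delta$, then (i) is Lemma \ref{ascent}.

For the remaining points let $\delta\to0$. The limit is complete and locally $\HH$, so we may lift its functions to $\HH$. Write the first factor as $(dy^2+d\theta^2)/(3y^2)$. The algebra $\n$ has dimension at least two and contains $\partial_\theta$. So it is spanned by $\partial_\theta$ and a Killing field $K$ of the second factor. After normalization,
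$$\phi^2=|K|/y,\qquad\ell_1\asymp1/y,\qquad\ell_2\asymp\max_{B(\cdot,1)}|K| .$$
Assertion (i) follows, since $|K|$ is unbounded.

By Lemma \ref{tube}(v) and \eqref{back}, rays ending in $\{\rho>\rho_0/2\}$ stay away from the axis. The Lie derivative of $\hat h$ along $y\partial_y$ is $\hat h$. So $\hat h(y\partial_y,\partial_x)-x/2$ is constant along these rays. It tends to zero backwards, hence vanishes. Thus $y\,\partial_yx=x/2$ on $\{\rho>\rho_0/2\}$.

In the second factor, start from $p$ along a geodesic on which $|K|$ increases to infinity. If $K$ has a zero, go radially away from it. Adjust $y$ so as to keep $x$ constant. The resulting path has speed at most $C\rho^{-1/2}$. Where $\rho\le2\rho_0$ we are near the zero of $K$, and $\log\rho$ increases at a rate at least $c/\rho-C\rho^{-1/2}$. These constants do not depend on $\rho_0$, which was chosen small, so the rate is positive. Hence the path stays in $\{\rho\ge\rho_0\}$, and $\ell_2\to\infty$ along it.

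Approximate a long piece of it by a path in $M$ starting at $p$. Points near this path are not enclosed, because $x$ increases with $y$ in the limit. By Lemma \ref{saddle} they are regular. Since $f_t\to0$ on the path, the flow of $Y$ moves it slightly into $Z_t$, fixing $p$. This proves (ii).
\end{proof}

\subsection{Counting components}

Call a point of $Z_t$ \emph{essential} if its component in $W_t$ has diameter more than two. Let $\mathcal C_t$ be the set of components of $Z_t$ which consist of essential points and do not meet $\cK$. They are compact.

\begin{Prop}\label{components}
We have $\#\mathcal C_t\le C$ for all $t$.
\end{Prop}

\begin{proof}
Let $p\in Z_t$ be essential and in the closure of $M\setminus\cK$. For a uniform $c$, no point of $B(p,c)$ is enclosed, since the enclosing sphere would miss $W_t$. So this ball is regular. Projecting short geodesics along the flow, we find a uniform $c_1$ such that $Z_t\cap B(p,c_1)$ lies in one component of $Z_t$.

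Let $\Sigma\in\mathcal C_t$. For $t-c\le t'\le t$, flow each point of $\Sigma$ backwards until $f_{t'}=0$. By transversality, this is a homeomorphism onto a compact, relatively open subset $\Sigma_{t'}$ of $Z_{t'}$. So $\Sigma_{t'}$ is a component. It is essential, since $W_{t'}$ contains $W_t$ and the flow segments. A point which has moved satisfies $\log x=t'$, because the backward flow increases $\rho$ near $\rho=\rho_0$.

We can continue in steps of uniform length as long as $\Sigma_{t'}$ misses $\cK$. Since $x$ is bounded below on $\Omega$, there is a first value $t(\Sigma)$ at which it meets $\cK$, say at $p(\Sigma)$. This point has moved, so $\log x=t(\Sigma)$ there. Also $\ell_2\le\delta$ on all of $\Sigma_{t(\Sigma)}$. By Lemma \ref{K}(ii), $p(\Sigma)\in\cV$.

Suppose that $p(\Sigma)$ and $p(\Sigma')$ are within a sufficiently small uniform distance, with $t(\Sigma)\le t(\Sigma')$. These two values are then close. So $\Sigma'$ can be continued to the value $t(\Sigma)$, where it meets $B(p(\Sigma),c_1)$. Hence $\Sigma'_{t(\Sigma)}=\Sigma_{t(\Sigma)}$, and flowing forwards gives $\Sigma'=\Sigma$.

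The points $p(\Sigma)$ are therefore uniformly separated in a set of bounded size. Bishop--Gromov bounds their number.
\end{proof}

\subsection{Completion of the proofs}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
By Bishop--Gromov, it suffices to cover $M$ by $C(D/r)^2$ balls of radius $Cr$, for $2\le r\le D$. By \eqref{range}, at most $CD/r$ multiples of $r$ lie near the range of $\log\ell_1$ or of $\log x$.

We first cover $\cK$. Iterate Lemma \ref{K}(i). After at most $Cr$ steps we reach $\cV$, or a point of $\{\ell_2\ge\delta\}$ where $\log\ell_1$ is within $C$ of $r\mathbb Z$. By Proposition \ref{size}(i), $CD/r$ balls of radius $Cr$ cover $\cK$.

Now let $d(p,\cK)>Cr$, and follow a ray backwards from $p$. By \eqref{rate}, within length $Cr$ we reach a point where $t=\log x$ lies in $r\mathbb Z$ and is smaller than $\log x(p)$ by a large constant. By \eqref{xm}, its distance from $p$ exceeds two. If $\rho<\rho_0$ there, go further back until $\rho=\rho_0$. This takes length at most one, since $xm\asymp1$ and $\rho_0$ is small. We arrive at a point $q\in Z_t$. The ray from $q$ to $p$ lies in $W_t$, so $q$ is essential. Enlarging the constant in the condition on $p$, we have $d(q,\cK)>2r$.

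For fixed $t$, choose a maximal $3r$-separated set of such points $q$. If the component of $Z_t$ through $q$ lies in $B(q,r)$, it belongs to $\mathcal C_t$. By Proposition \ref{components} there are at most $C$ such $q$.

Otherwise, $Z_t\cap\overline{B(q,r)}$ contains a connected set joining $q$ to $\partial B(q,r)$. It has size at least $cr$, and it lies in $\{\ell_3\ge\delta_3\}$ by Lemma \ref{tube}(iv). But $Z_t\subset\{\log x=t\}\cup\{\rho=\rho_0\}$, so Proposition \ref{size}(ii), (iii) give
$$|Z_t\cap\{\ell_3\ge\delta_3\}|\le CD .$$
Hence there are at most $CD/r$ points $q$ for each of the $CD/r$ values of $t$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Apply the above construction of $q$ with $r=2$, to a point $p$ with $\ell_3\le\delta_3$ which is not near $\cK$. The bound on $d(p,q)$ does not depend on $\delta_3$, so $\ell_3(q)\le\sqrt{\delta_3}$. By Lemma \ref{tube}(iv), $q$ lies in a member of $\mathcal C_t$ of diameter at most one. Proposition \ref{components} gives $|\{\ell_3\le\delta_3\}|\le CD$.

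Take $k=2$ and $T=\infty$ in Proposition \ref{flux}. For each $i$, consider the union of the sets
$$E_i,\qquad\{\ell_2\ge1/i\},\qquad\{\ell_3\le\delta_3\},\qquad\{\rho\le2\rho_0\},$$
and of the supports of those $\theta_a$ with $|\cD(\theta_a\zeta)|\ge1/i$. By Propositions \ref{flux} and \ref{size}, its $i$-neighborhood has size at most $C(i)D$.

A sequence of points outside these neighborhoods subconverges to a limit of rank two with $\rho\ge2\rho_0$. As in the proof of Proposition \ref{edge}, $x^2$ is harmonic on this limit. By Lemma \ref{rigid} the charts converge to balls of $\HH$, which proves the theorem.
\end{proof}

\begin{Rem}
The bound on $\chi(M)$ was used only to bound the volume and to obtain the set $S$. Nothing about the metric near $S$ was needed beyond the Bishop--Gromov inequality. Thus the proof allows curvature to concentrate inside the collapsed part, and it needs no lower bound on the volume.
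\end{Rem}

\end{document}
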